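\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\def\BF{{\mathbf F}_2}
\def\BZ{{\mathbf Z}}
\def\BK{{\mathbf K}}
\def\CA{{\mathcal A}}
\def\CG{{\mathcal G}}
\def\CH{{\mathcal H}}
\def\CI{{\mathcal I}}
\def\CK{{\mathcal K}}
\def\CV{{\mathcal V}}
\def\Ga{{\mathfrak a}}
\def\Gb{{\mathfrak b}}
\def\Gk{{\mathfrak k}}
\def\Gq{{\mathfrak q}}
\def\PP{{\mathsf P}}
\def\br#1{[\![#1]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\begin{document}
\title{Higher representations and a four-dimensional field theory at odd roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
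\maketitle

\begin{abstract}
For every odd $p\ge3$, we construct a $(3+1)$-dimensional field theory on pointed $3$-manifolds and smooth cobordisms. On integral homology spheres, it categorifies the $SO(3)$ Witten--Reshetikhin--Turaev invariant at a $p$-th root of unity. Its cobordism maps distinguish homeomorphic smooth $4$-manifolds. The main tool is a family of strand algebras for $\mathfrak{sl}_2^+$, together with their matrix factorizations. This realizes the proposal of Crane and Frenkel for $\mathfrak{sl}_2$, in the form in which Heegaard Floer homology is a field theory.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Higher representations}

Crane and Frenkel \cite{CrFr} proposed that quantum invariants of $3$-manifolds should be the shadow of a four-dimensional theory, built from a categorified quantum group at a root of unity and sensitive to smooth structures. Manion and Rouquier \cite{MaRou} showed that the Heegaard Floer theory of surfaces is governed by higher representations of $\mathfrak{gl}(1|1)^+$. They suggested that it should serve as a model for simple Lie algebras in dimensions $3$ and $4$. Shende and Zhou \cite{ShZh} have since recovered their gluing theorem geometrically, as part of an open two-dimensional field theory.

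Several parts of the picture are in place for $\mathfrak{sl}_2$. Khovanov and Qi \cite{KhQi} categorified the positive half of the small quantum group at prime roots of unity. Khovanov homology gives invariants of $4$-manifolds \cite{MWW}, and these detect exotic structures \cite{ReWi}. The non-semisimple quantum invariants of surfaces and $3$-manifolds have been described by the homology of configuration spaces \cite{BPS,DeMa,An}. In this article, we construct a single theory, defined on all closed $3$-manifolds and all smooth cobordisms, that categorifies the quantum invariant and detects exotic structures.

\subsection{Field theory}

A \emph{pointed $3$-manifold} is a closed connected oriented $3$-manifold with an embedded ball. A \emph{cobordism} is a connected oriented smooth cobordism with an embedded $B^3\times[0,1]$ joining the two balls, up to diffeomorphism. This is the category on which $\widehat{HF}$ is a functor.

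Fix an odd integer $p\ge3$ and put $\zeta=e^{2\pi i/p}$. Let $\tau_\zeta$ be the $SO(3)$ Witten--Reshetikhin--Turaev invariant, normalized by $\tau_\zeta(S^3)=1$.

\begin{thm}\label{th:main}
There is a functor $H_p$ from pointed $3$-manifolds and cobordisms to finite-dimensional $\BF$-vector spaces, with the following properties.
\begin{enumerate}
\item We have $H_p(S^3)=\BF$ and $H_p(Y\#Y')\simeq H_p(Y)\otimes H_p(Y')$. The space $H_p(S^1\times S^2)$ is an exterior algebra on $p-1$ generators.
\item If $Y$ is an integral homology sphere, then $H_p(Y)$ is $\BZ$-graded up to an overall shift, and for some $j$ we have
$$\sum_k z^k\dim H_p^k(Y)=\pm\zeta^j\,\tau_\zeta(Y).$$
Here $z$ is $-\zeta$ or $-\zeta^{-1}$, according to the orientation conventions.
\end{enumerate}
\end{thm}

The factor $\pm\zeta^j$ is exactly the effect of a shift of the grading.

\subsection{Smooth structures}

Let $X$ be a compact connected oriented $4$-manifold with non-empty connected boundary. Removing a ball and choosing a framed path to the boundary, we obtain a vector $H_p(X)\in H_p(\partial X)$.

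\begin{thm}\label{th:exotic}
If $X$ is a Stein domain, then for a suitable path one of $H_p(X)$ and $H_p(-X)$ is non-zero. If $X$ has $S^2\times S^2$ as a connected summand, then both vanish for every path. For each odd $p\ge3$, the functor $H_p$ distinguishes two homeomorphic compact simply connected $4$-manifolds.
\end{thm}

No gauge theory and no holomorphic curves are used.

\subsection{Strand algebras}

To a surface with a system of arcs, we associate an algebra $\CA$ over a ring of symmetric polynomials. An arc carrying $k$ strands contributes the symmetric polynomials in $k$ variables. This ring is Morita equivalent to the algebra that categorifies the weight $k$ part of $U_q(\mathfrak{sl}_2^+)$. We show that arcslides induce equivalences of categories of complexes, and that these satisfy the relations of the mapping class groupoid.

In \cite{MaRou}, a differential kills the objects with two strands on an arc. We kill the objects with $p$ strands on an arc by passing to matrix factorizations of $\sum x_r^p$. A handlebody then defines an object, with $p-1$ strands on each meridian, and $H_p(Y)$ is the space of maps between the two handlebodies of a Heegaard splitting.

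The passage to dimension $4$ uses only a K\"unneth formula and a computation in genus one. The difficulty is to show that dragging the foot of a handle through the $3$-manifold has no effect. We deduce this from a commutator relation between handle moves (Lemma \ref{le:drag}).

\subsection{Earlier work and further remarks}

The use of arcslides follows Lipshitz, Ozsv\'ath and Thurston \cite{LOT1,LOT2} and Zhan \cite{Zh}. The product in $\CA$ comes from the shuffle product of a cohomological Hall algebra \cite{KoSo}, and our filtrations are of the kind used for singular Soergel bimodules \cite{Wi}. Related algebras for the cylinder occur in \cite{ADLSZ}. The potential $\sum x_r^p$, and the vanishing it produces, come from $\mathfrak{sl}_N$ link homology \cite{KhRo,Wu}. At the level of homology classes, handlebodies are represented by $p-1$ points on each meridian in \cite{DeMa,An}. The cobordism maps are modelled on those of \cite{OsSz2,Ju}, and the first statement of Theorem \ref{th:exotic} is an analog of a result of Plamenevskaya \cite{Pl}.

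Like $\widehat{HF}$, our theory is not defined on disconnected manifolds. We work over $\BF$, we do not fix an absolute grading, and we compute the Euler characteristic only for integral homology spheres.

\subsection{Structure of the article}

We introduce the algebras in \S\ref{se:algebras} and study arcslides in \S\ref{se:slides}. In \S\ref{se:handlebodies}, we construct a category whose objects are handlebodies. The functor $H_p$ is constructed in \S\ref{se:cobordisms}. We prove Theorem \ref{th:exotic} in \S\ref{se:Stein} and compute the Euler characteristic in \S\ref{se:Euler}.

\section{Strand algebras}\label{se:algebras}

We put $N=p-1$. All algebras are over $\BF$, and their products are read from left to right.

\subsection{Arc systems}

Let $\Sigma$ be a compact connected oriented surface of genus $g$, with one parametrized boundary circle and a base point on it. An \emph{arc} is a simple based loop, up to isotopy. An \emph{arc system} $\Ga$ is a set of $2g$ disjoint arcs with connected complement.

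We spread the ends of the arcs along a boundary interval and number them from $1$ to $4g$. For $1\le i<4g$, there is an \emph{arrow} $\rho_i$ from the arc with end $i$ to the arc with end $i+1$. These two arcs are distinct. A \emph{flow} is an element of the lattice $L$ with basis the arrows. The quiver so defined is a spine of $\Sigma$, so the closed flows form $H_1(\Sigma)$.

A \emph{path} is a constant path at an arc, or a sequence $\rho_i\rho_{i+1}\cdots\rho_j$. The product of two paths is their concatenation if this is a path, and $0$ otherwise.

An arrow $\rho:a\to b$ is a corner of a triangle with a third side $c$. The \emph{slide along $\rho$} replaces $b$ by $c$. We say that $b$ slides over $a$. An \emph{arcslide} is a slide or the inverse of a slide.

\begin{lemma}\label{le:connected}
Two arc systems containing a set of arcs $\Gb$ are related by arcslides that do not move $\Gb$.
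\end{lemma}

\begin{proof}
Triangulations containing $\Gb$ are related by flips of arcs outside $\Gb$ \cite{Ha}. The arc systems in a triangulation are the complements of the spanning trees of the dual graph. Two triangulations related by such a flip have a common arc system containing $\Gb$. By the exchange property of spanning trees, it is enough to consider the replacement of one arc $u$ by a disjoint arc $u'$. The union of the two systems cuts $\Sigma$ into two polygons, one of which does not contain $\partial\Sigma$. We slide $u$ across its other sides until we reach $u'$.
\end{proof}

\subsection{Definition}

Fix $n\ge0$. Let $\BK=\BF(x_1,\ldots,x_n)$ and let $R$ be the ring of symmetric polynomials in the $x_r$. A \emph{tuple} is a sequence $\pi=(\pi_1,\ldots,\pi_n)$ of paths, called its strands. We attach the variable $x_r$ to $\pi_r$.

An integer-valued function $X$ on paths assigns to a tuple the \emph{divisor} $\sum_rX(\pi_r)[x_r]$, of degree $|X|$. In particular, we have the divisors $S_a$ and $T_a$ of strands that start and end at the arc $a$, and the divisor $D_i$ of strands that use $\rho_i$. A tuple has a source weight $m=(|S_a|)_a$, a target weight, and a flow $\delta=\sum|D_i|\rho_i$. A polynomial in some divisors means a polynomial that is symmetric in each of them.

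Given a quadratic form $q$ in divisors, with integral polarization, we put
$$\br{q}=\prod_{r<s}(x_r+x_s)^{q(\pi_r+\pi_s)-q(\pi_r)-q(\pi_s)}.$$
Thus $\br{X^2/2}$ is a Vandermonde determinant, and $\br{XY}$ is the resultant $\Res(X,Y)$ with the factors $x_r+x_r$ omitted.

Consider two composable tuples, and distinguish their divisors by $'$ and $''$. We put
$$\chi=\sum_iD_i'D_i''-\sum_iD'_{i+1}D''_i
\qquad\text{and}\qquad\pi'\cdot\pi''=\br{-\chi}\,\pi'\pi''.$$
Since $\chi$ is bilinear in flows, this defines an associative $\BK$-algebra with basis the tuples, the \emph{generic algebra}.

Let $\CA(m,\delta)$ be the set of sums $\sum f(\pi)\pi$, over tuples of source weight $m$ and flow $\delta$, where $f$ is a polynomial in the $S_a$ and the $D_i$. We put $\CA=\CA(\Ga)=\bigoplus\CA(m,\delta)$ and $R_m=\CA(m,0)$.

\begin{lemma}\label{le:generation}
$\CA$ is an $R$-subalgebra of the generic algebra. It is generated by the $\CA(m,k\rho_i)$, for $k\ge0$.
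\end{lemma}

\begin{proof}
The divisor $T_a$ is $S_a$ plus the incoming $D_i$ minus the outgoing ones. So its symmetric functions are polynomials in the $S_a$ and the $D_i$. Given polynomials $f'$ and $f''$, the shuffle sum
$$\sum_{D_i=D_i'+D_i''}f'f''\prod_i\frac{\Res(D'_{i+1},D''_i)}{\Res(D'_i,D''_i)}$$
is a polynomial. Evaluate it at a tuple. A term vanishes unless, on every strand, the arrows in $D'$ form an initial segment. The remaining terms are those of the product in the generic algebra.

When arrows are multiplied in increasing order, we have $\chi=0$, and each tuple has exactly one such factorization. This gives the second statement.
\end{proof}

Note that a non-zero $\CA(m,k\rho_i)$ is a polynomial ring, generated by the rings $R_m$ of its source and its target.

\subsection{Filtrations}

A \emph{network} is a finite acyclic directed graph whose edges carry divisors of fixed degrees. Its ring is the ring of polynomials in these divisors, modulo the condition that the incoming and the outgoing divisors have the same sum at each inner node. This ring is obtained from that of the sources by successively choosing splittings of divisors. So it is a complete intersection, free over $R$, and it is a ring of functions on the ways to route the $x_r$ through the network.

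\begin{lemma}\label{le:Mackey}
\begin{enumerate}
\item Consider a node $X_1+X_2=Y_1+Y_2$, and let $Z_{ij}$ be the part routed from $X_i$ to $Y_j$. Filter its ring by the support conditions $|Z_{11}|\ge k$. The subquotients are the rings of polynomials in the $Z_{ij}$, multiplied by $\br{Z_{11}Z_{22}}$.
\item Consider an arc with source $S$ and target $T$. Let $I,O$ be the incoming and outgoing divisors at one end, and $P,Q$ those at the other end. Take the ring of polynomial functions on routings with no strand from $I$ to $Q$ or from $P$ to $O$. Filter it by the degree of the part $Q^\circ$ of $Q$ that comes from $S$. The subquotients are the rings of the networks
$$P=H+P^\circ,\quad Q=H+Q^\circ,\quad S=Q^\circ+S^\circ,\quad T=P^\circ+T^\circ,\quad I+S^\circ=O+T^\circ,$$
multiplied by $\br{P^\circ Q^\circ}$.
\item These filtrations remain valid after gluing along edges. The ring $\CA(m,\delta)$ is obtained by gluing the rings in (2), and it is free over $R$.
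\end{enumerate}
\end{lemma}

\begin{proof}
Let $\CV$ be a complex vector space of dimension the total degree. The ring in (1) is the $GL(\CV)$-equivariant cohomology, with coefficients in $\BF$, of a product of two Grassmannians. The orbits are classified by $|Z_{11}|$. The Gysin sequences split for parity reasons, and the Euler class of the normal bundle to an orbit is $\Res(Z_{11},Z_{22})$.

For (2), consider pairs of flags $\CV_I\subset\CV_{I+S}$ and $\CV_Q\subset\CV_{Q+T}$. The allowed routings correspond to the orbits in the open set where $\CV_I\cap\CV_Q=0$ and $\CV_{I+S}+\CV_{Q+T}=\CV$. By parity, the cohomology of this set is a quotient of that of the space of all pairs of flags, and it embeds in the product of the cohomologies of its orbits. So it is the ring in (2). Stratify by $|Q^\circ|=\dim(\CV_Q\cap\CV_{I+S})$. The cohomology of a stratum is the ring of the network displayed. Its normal bundle is $\Hom(\CV_Q\cap\CV_{I+S},\CV/(\CV_Q+\CV_{I+S}))$, with Euler class $\Res(P^\circ,Q^\circ)$.

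Gluing identifies the symmetric functions of the two halves of an edge. Gluing subquotients gives a network, which is acyclic because the arrows are ordered along the boundary. So the gluing equations form a regular sequence on every subquotient, and gluing is exact. The glued ring is thus free over $R$. Generically, it is the ring of functions on tuples, so it is $\CA(m,\delta)$. A tuple is determined by its divisors, hence no strand occurs in both arguments of one of the resultants above.
\end{proof}

\begin{lemma}\label{le:Koszul}
Fix a divisor $G$ of positive degree. Consider the sum over all degrees of $V$ of the polynomials in $U$ and $V$ with $U+V=G$, multiplied by $\br{V^2/2}$. With the differential $(df)(U,V)=\sum_{x\in V}f(U+x,V-x)$, this is a contractible complex of modules over the polynomials in $G$.
\end{lemma}

\begin{proof}
It is the exterior algebra on the ring of functions on $G$, and $d$ is multiplication by the basis vector $1$.
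\end{proof}

The lemma still applies if we add to $V^2/2$ a form in $G$ and in other divisors.

\subsection{Gradings and functors}

Let $\CG$ be the groupoid whose objects are the weights and whose arrows are the triples $(\delta,e,h)\in L\times\BZ\times\BZ$, going from a weight to its translate by the boundary of $\delta$. Composition adds the entries and subtracts $\chi(\delta',\delta'')$ from $e$. The algebra $\CA$ is $\CG$-graded, with $e$ the polynomial degree and $h=0$.

Let $\PP_m$ be the projective module of weight $m$, and let $\Tw(\CA)$ be the differential category of bounded complexes of graded projective modules, with $h$ the homological degree. A \emph{functor} $\CA'\to\Tw(\CA)$ will mean a strictly unital $R$-linear $A_\infty$-functor that is homogeneous for an equivalence of grading groupoids preserving the central arrows $(0,e,h)$. Only finitely many pairs $(\delta,h)$ occur in a $\Hom$-complex. Hence functors and their natural transformations have finitely many non-zero components.

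\begin{lemma}\label{le:formal}
Let $(M_m)$ be a family of objects of $\Tw(\CA)$. Assume that $H^*\End(\bigoplus M_m)$ is free over $R$, and that the homological degree of a class is determined by its flow. Then every graded map from an $R$-free algebra to this cohomology lifts to a functor, unique up to homotopy.
\end{lemma}

\begin{proof}
The obstructions to existence and uniqueness lie in homological degrees strictly below the one determined by the flow.
\end{proof}

\subsection{Matrix factorizations}

Put $W=\sum x_r^p\in R$. A \emph{factorization} is a finite sum of modules $\PP_m$ with an endomorphism $d$ such that $d^2=W$. We work in the homotopy category. A functor $\Phi$ acts on factorizations by $d\mapsto\sum_k\Phi_k(d,\ldots,d)$, and homotopic functors have isomorphic actions.

We grade factorizations by the flow and by the \emph{total degree} $2e+ph$, so that $d$ has total degree $p$. As in \cite{LOT1}, a factorization is \emph{gradable} if it is graded by a transitive $\CG$-set. We require the total degree to act freely on that set. A map is \emph{homogeneous} if it is graded for some identification of the grading sets. A gradable factorization has a $\CG$-graded \emph{lift}, which is infinite in general.

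Discarding the terms of non-zero flow in $d$ gives a factorization over each $R_m$, the \emph{component} of weight $m$. The terms of non-zero flow form a nilpotent ideal. By the perturbation lemma, we can therefore replace the components by homotopy equivalent ones.

\begin{lemma}\label{le:spinor}
Consider the potential $\sum x_r^p$ on the symmetric polynomials in $k$ variables. If $k\ge p$, every factorization is contractible. If $k=N$, there is a graded factorization $K$ with $\End(K)=\BF$, and every graded factorization is equivalent to a sum of shifts of $K$.
\end{lemma}

\begin{proof}
Let $e_i$ be the elementary symmetric functions. If $k\ge p$, then $\partial W/\partial e_p=1$, so $\partial d/\partial e_p$ is a contraction. If $k=N$, Newton's formula gives $W=\sum_{i\le N/2}e_iu_i$, where $u_i$ is $e_{p-i}$ plus decomposable terms. The $e_i$ and $u_i$ for $i\le N/2$ are coordinates. Let $K$ be the Koszul factorization of this expression. The statement is Kn\"orrer periodicity, which holds in every characteristic \cite{So}.
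\end{proof}

We also write $K$ for tensor products of copies of $K$. Let $z$ be a primitive $2p$-th root of unity. The graded rank of a contractible factorization vanishes at $z$. That of $K$ does not, as it is a product of factors $1-z^{-2i}$ with $0<i<p$.

\section{Arcslides}\label{se:slides}

\subsection{Koszul complexes}

Consider the slide from $\Ga$ to $\Ga'$ along $\rho:a\to b$, with new arc $c$. We name arrows by their divisors. Let $D$ be the arrow $\rho$, and let $I$ and $O$ be the arrows before and after it. Let $P$ and $Q$ be the incoming and outgoing arrows at the other end of $a$, and $P_3$ and $Q_3$ those at the other end of $b$. Some of these may coincide or be absent. In $\Ga'$, the arrows $I$ and $O$ are consecutive, and there is a new arrow $F:c\to a$ between $P$ and $Q$.

Let $m$ be a weight for $\Ga'$, with divisors $A$ on $a$ and $C$ on $c$. We define a complex $M_m$ over $\CA(\Ga)$. Its term of degree $-j$ is the projective module with $m_a+j$ strands on $a$ and $m_c-j$ strands on $b$, with scalars extended to the polynomials in $A$, $J$ and $C-J$, where $|J|=j$. We say that the strands of $J$ sit at $c_a$ and those of $C-J$ at $c_b$. The differential $\partial_\rho$ is the sum, with coefficient $1$, of all tuples that move one strand from $c_a$ to $c_b$ along $\rho$. It is $R_m$-linear and has square zero. We call the term of degree $0$ the \emph{leading term}.

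\begin{thm}\label{th:slide}
There is an isomorphism $\CA(\Ga')\simeq H^*\End(\bigoplus M_m)$. It lifts to a functor $\CA(\Ga')\to\Tw(\CA(\Ga))$, which is an equivalence on complexes and on factorizations, and which preserves the homology classes of closed flows.
\end{thm}

\subsection{Proof of the slide theorem}\label{se:proofslide}

We use the subscripts $s$ and $t$ for source and target. Elements of $\End(\bigoplus M_m)$ are sums of tuples whose ends are labelled by $a$, $c_a$, $c_b$ or other arcs. The dual of the extension of scalars is described by the trace form. So the allowed coefficients are the polynomials multiplied by $\br{-A_sJ_s}$.

\subsubsection{The generic algebra}

Assume first $n=1$. Describe a path by the places where it enters and leaves the arcs $a$ and $b$. The differential cancels four pairs:
\begin{gather*}
(I\to c_a,\ I\to c_b),\qquad(a\to c_a,\ a\to c_b),\\
(c_b\to O,\ c_a\to O),\qquad(c_a\to c_a,\ c_a\to c_b).
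\end{gather*}
We call the other paths \emph{distinguished}. They correspond to the paths of $\Ga'$, with $c_b\to c_b$ standing for the constant path at $c$. The cohomology is the algebra $\CA(\Ga')$ for $n=1$.

For general $n$, put $F=O+P-D-(J_t-J_s)$. This defines a flow for $\Ga'$, which is preserved by the differential. We have $A_t-A_s=I+F-O-Q$. Let $\chi^{\rm new}$ be the form $\chi$ for $\Ga'$. Then
$$\chi-\chi^{\rm new}=(D'-O')(D''-I'')-(F'-Q')(F''-P'').$$
Put $U=D-O$ and $X=P-F=U+J_t-J_s$, and define
$$w=U^2/2+X(O-I-A_s)+J_s(O-I).$$
Expanding, we find
\begin{align*}
w(\pi'\pi'')-w(\pi')-w(\pi'')={}&U'U''+\bigl(X'-(J'_t-J'_s)\bigr)(O''-I'')\\
&+X''(O'-I'+A'_t-A'_s),
\end{align*}
and this is $\chi-\chi^{\rm new}$.

From now on, we use the basis $\br{-w}\pi$. In this basis, the product is twisted by $\chi^{\rm new}$, and $\partial_\rho$ still has coefficients $1$. So, over $\BK$, we have the twisted $n$-th tensor power of the differential algebra for $n=1$. Its cohomology is the generic algebra of $\Ga'$. The class of a cocycle is given by its coefficients on tuples of distinguished paths.

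\subsubsection{The lattice}

The allowed coefficients are now the polynomials multiplied by $\br{q}$, where
$$q=w-A_sJ_s=U^2/2+(U+J_t)(O-I-A_s).$$
We filter the complex using Lemma \ref{le:Mackey}. Each step adds a term to $q$.

First apply part (2) at $a$ and at $b$, to remove the strands using $P,Q,P_3,Q_3$. Then apply part (1) to split $P^\circ=P_a+P_c$ according to whether a strand ends at $a$ or at $c_a$. Split $Q^\circ=Q_a+Q_c$ similarly. We can choose the filtrations so that the added terms are
$$(P_a+P_c)(Q_a+Q_c)+P_3^\circ Q_3^\circ+P_cA_t^\circ+Q_aJ_s^\circ,$$
where $A_t=A_t^\circ+P_a$, $J_t=J_t^\circ+P_c$, $A_s=A_s^\circ+Q_a$ and $J_s=J_s^\circ+Q_c$. These filtrations are preserved by the differential. Let $C_s^\circ$ and $C_t^\circ$ be what is left on $c$. The remaining nodes are
$$I+A_s^\circ+J_s^\circ=A_t^\circ+J_t^\circ+D\qquad\text{and}\qquad D+(C_s^\circ-J_s^\circ)=(C_t^\circ-J_t^\circ)+O.$$

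Apply part (1) to the second node. Let $B$ be the part of $D$ that ends at $c_b$, and let $B_1$ be the part of $O$ that starts at $c_b$. We add $BB_1$ to $q$, and we have $U=B-B_1$. The differential of the target moves a strand from $J_t^\circ$ to $B$. The form is $B^2/2$ plus a form in $B+J_t^\circ$ and the other divisors. By Lemma \ref{le:Koszul}, the cohomology for this differential is obtained by restricting to $B=J_t^\circ=0$.

The first node now reads $(I+A_s^\circ)+J_s^\circ=A_t^\circ+(O-B_1)$. Apply part (1), writing $J_s^\circ=J_a+J_O$ and $I+A_s^\circ=Y_a+Y_O$ according to the destination. We add $J_OY_a$. The differential of the source moves a strand from $B_1$ to $J_O$. Put $G=B_1+J_O$. We have $O-I-A_s^\circ=G-Y_a$ and $A_t^\circ=Y_a+J_a$, and the form becomes
$$J_O^2/2-G^2/2+G(Y_a+Q_a+P_c)+q_1,$$
where
$$q_1=P_c(J_a+Q_c)+(P_a+J_a)Q_a+P_aQ_c+P_3^\circ Q_3^\circ.$$
By Lemma \ref{le:Koszul} again, only $G=0$ contributes.

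All the surviving subquotients lie in homological degree $|F|-|P|$, so the spectral sequences degenerate. Hence the cohomology $E$ is free over $R$. It is a lattice in the generic algebra of $\Ga'$, filtered by network rings multiplied by $\br{q_1}$.

\subsubsection{Comparison}

We now filter $\CA(\Ga')$. Apply part (2) of Lemma \ref{le:Mackey} at $c$ to the arrows $P,F$, and at $a$ to the arrows $F,Q$. This contributes $P_c(J_a+Q_c)$ and $(P_a+J_a)Q_a$. Apply part (1) along $F$, and at the remaining node of $c$. This contributes $P_aQ_c$ and $P_3^\circ Q_3^\circ$. So $\CA(\Ga')$ and $E$ have the same subquotients.

When the flow is a multiple of one arrow, there is a single subquotient, and the two lattices agree. Lemma \ref{le:generation} gives $\CA(\Ga')\subset E$. The two lattices have the same determinant, hence they are equal.

Lemma \ref{le:formal} provides the functor. The complexes $M_m$ generate, by induction on the weight of $b$. On flows, the functor is given by
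\begin{equation}\label{eq:flows}
F\mapsto-\rho,\qquad O\mapsto O+\rho,\qquad P\mapsto P+\rho,
\end{equation}
where $\rho$ is added twice if $O=P$, and the other arrows are fixed. This preserves homology classes. \qed

\subsection{Relations}

\begin{thm}\label{th:relations}
The composite of the functors along a closed sequence of arcslides is homogeneously isomorphic to the identity.
\end{thm}

\begin{proof}
By \cite[Theorem 6.2]{Be}, the relations among arcslides follow from those below.
\begin{enumerate}
\item[(T)] Three successive slides in one triangle give the identity.
\item[(S)] Let $\rho,\rho'$ be two arrows that do not form an oriented cycle. Slide along arrows in their span, starting with $\rho$ or with $\rho'$, until both have been reversed. The two sequences agree.
\end{enumerate}
Under (\ref{eq:flows}), the first sequence in (S) uses the flows $\rho,\rho'$ or $\rho,\rho+\rho',\rho'$. The second uses $\rho',\rho$ or $\rho',\rho+\rho',\rho$. For arrows that are not composable, (S) is the commutation relation. Otherwise, it is one of the two pentagons.

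We first show that the relations hold on objects. Index the graded projectives by their flow $\lambda$ from a base weight, and index $M_\lambda$ by its leading term. The categories generated by the $\PP_\lambda$ form a semi-orthogonal decomposition, for the order given by any generic linear form that is positive on arrows. By Lemma \ref{le:Koszul}, we have $\Hom(\PP_{\lambda-k\rho},M_\lambda)=0$ for $k>0$. So the slide is the mutation that reverses the order on each line $\lambda+\BZ\rho$.

For (S), fix $\lambda$ and restrict to the indices $\lambda-i\rho-j\rho'$ with $i,j\ge0$. Finitely many of these have non-negative weights. Rotate a linear form, positive on $\rho$ and $\rho'$, through a half turn. When it crosses the kernel of a current arrow, we perform the slide. At any other crossing, we exchange components that are mutually orthogonal. Every pair of components is exchanged exactly once. By the braid relations for mutations, both directions of rotation give the dual decomposition.

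For (T), restrict to one line, on which $m_a+m_b=k$. Let $\CI_j$ be generated by the projectives with at most $j$ strands on $b$. A slide replaces the chain of subcategories $\CI_j$ by the chain of their right orthogonals. In \S\ref{se:proofslide}, take the target to have no strand on $c$, and regard $O$ as the target divisor on $b$. The computation shows that $\Hom(M_m,\PP_{m'})=0$ when $m_c>m'_a$. So $\CI_j^{\perp\perp}$ contains the $j+1$ components with at least $k-j$ strands on $b$.

We claim that these generate it. A perfect complex over a graded polynomial ring with no positive self-extensions is a shifted free module. Apply this, by induction on $j$, in the quotient $\CI_j^{\perp\perp}/\CI_{j-1}^{\perp\perp}$. The claim follows, and it gives $\CI_j^{\perp\perp\perp}=\CI_{k-j-1}$. So three slides restore the decomposition.

In both cases, the composite $\Phi$ permutes the components of the decomposition. By the remark on perfect complexes, it permutes the $\PP_m$ up to shifts. For $n=1$, one checks directly that it fixes each arc. Over $\BK$, it is a twisted tensor power of the functor for $n=1$. So $\Phi$ is a graded automorphism of $\CA$ that is the identity on every $R_m$.

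It sends an arrow to an arrow with the same source and target. It cannot exchange two parallel arrows, since it preserves the homology class of their difference. So it acts on $\CA(m,k\rho_i)$ by a unit of a polynomial ring over $\BF$, and this unit is $1$. We conclude by Lemma \ref{le:generation}.
\end{proof}

From now on, we identify the categories of factorizations of all arc systems.

\section{Handlebodies}\label{se:handlebodies}

From now on, $n=gN$.

\subsection{Objects}

Let $\Gb$ be a set of $g$ arcs of an arc system, spanning a Lagrangian subgroup of $H_1(\Sigma)$. Let $X_\Gb=\PP_m\otimes K$, where $m$ is $N$ on $\Gb$ and $0$ elsewhere. A gradable factorization has \emph{type $\Gb$} if two conditions hold. It is equivalent to $X_\Gb$ with a differential perturbed by terms of non-zero flow. The stabilizers of its grading set map isomorphically onto the span of $\Gb$.

An arc $f\in\Gb$ is \emph{innermost} if no other arc of $\Gb$ has an end between the two ends of $f$. Let $\xi$ be the path joining these ends. Since $\chi(\xi,\xi)=1$, the part of $\CA$ from $m$ to $m$ whose flow is a multiple of $\xi$ is $R_m\otimes\Lambda$. Here $\Lambda$ is the exterior algebra on $\xi_0,\ldots,\xi_{N-1}$, and $\xi_j$ moves one strand along $\xi$ with coefficient $x^j$. Products of the $\xi_j$ are the Schur polynomials. We normalize the total degree so that $\xi_j$ has degree $p+2j$.

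A factorization of type $\Gb$ is \emph{closed along $f$} if the term of flow $\xi$ in its differential represents $\xi_0$.

\begin{lemma}\label{le:transfer}
The object $X_\Gb$, the property of having type $\Gb$, and the property of being closed along $f$ do not depend on the arc system containing $\Gb$. They are also preserved when one arc of $\Gb$ slides over another, provided, for the last property, that $f$ is not moved and remains innermost.
\end{lemma}

\begin{proof}
If the arc that moves has weight $0$, then $M_m$ is its leading term. If it slides over an arc of weight $N$, the other terms of $M_m\otimes K$ are contractible by Lemma \ref{le:spinor}. In both cases $X_\Gb$ is preserved, hence so is the type, by the perturbation lemma. The flow $\xi$ is not a sum of two non-zero flows of endomorphisms of $X_\Gb$. So the class of the corresponding term is transferred by the map induced on the cohomology of $\End(X_\Gb)$. That map preserves $\xi_0$, which is the class of lowest degree with this flow. We conclude by Lemma \ref{le:connected}.
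\end{proof}

Let $\alpha=(\alpha_1,\ldots,\alpha_g)$ be a cut system. Cutting along $\alpha$ turns $\Sigma$ into a disc with $2g$ holes. A \emph{foot} is an arc of that disc enclosing exactly one hole. Let $\Gb$ consist of $g$ disjoint feet, one for each $\alpha_i$. They are all innermost, and the endomorphism algebra of $\PP_m$ is $R_m\otimes\Lambda^{\otimes g}$. Let $T(\Gb)$ be $X_\Gb$ with the sum of the $g$ elements $\xi_0$ added to its differential.

\begin{lemma}\label{le:unique}
We have $\End T(\Gb)=\Lambda^{\otimes g}$. A factorization of type $\Gb$ that is closed along every foot is isomorphic to $T(\Gb)$, by a unique homogeneous isomorphism.
\end{lemma}

\begin{proof}
The first statement holds because $\Lambda$ is commutative and $\End(K)=\BF$. Since $\BF$ is quasi-isomorphic to the endomorphism complex of $K$, we can assume that the perturbation lies in the augmentation ideal of $\Lambda^{\otimes g}$. It is homogeneous and contains the $g$ elements $\xi_0$. All other monomials have degree greater than $p$, so it is their sum. The only homogeneous unit of $\Lambda^{\otimes g}$ is $1$.
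\end{proof}

\subsection{Flips}

Consider two disjoint arcs $f$ and $f^*$ that bound an annulus, with one corner on each side. Assume that $f\in\Gb$ and that the other arcs of $\Gb$ avoid the annulus. Let $\Gb^*$ be obtained by replacing $f$ by $f^*$.

Triangulate the annulus by two arcs $b$ and $b'$. There is an arc system $\Gk$ that contains $b$, $b'$ and $\Gb\setminus\{f\}$, and that has two parallel arrows $\rho,\rho':b\to b'$. The slides along $\rho$ and $\rho'$ replace $b'$ by $f$ and by $f^*$, respectively.

\begin{lemma}\label{le:flip}
A factorization $Z$ of type $\Gb$ has type $\Gb^*$ if and only if it is closed along $f$. In that case, it is closed along $f^*$.
\end{lemma}

\begin{proof}
The two slides preserve the coordinates of a flow along the arrows other than $\rho$ and $\rho'$. So we can discard all terms whose flow is not in the span of $\rho$ and $\rho'$. This does not change the components of $Z$ in any of the three systems. The perturbation of $X_\Gb$ can then be taken in $\Lambda$.

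Assume $Z$ is closed along $f$, so that the perturbation is $\xi_0$. In $\Gk$, the object $X_\Gb$ is $(M_m\otimes K,\partial_\rho)$. The class $\xi_0$ is represented by $\partial_{\rho'}$, since $\br{w}=1$ on its tuples. By Lemma \ref{le:formal}, we obtain
\begin{equation}\label{eq:Kronecker}
Z\simeq(M_m\otimes K,\ \partial_\rho+\partial_{\rho'}).
\end{equation}
This is symmetric in $\rho$ and $\rho'$. So $Z$ has type $\Gb^*$ and is closed along $f^*$.

Assume now that $Z$ has both types. Take a lift of $Z$ and keep one coset of $\BZ\rho+\BZ\rho'$. The indices of this coset form a strip in $\BZ^2$. In $\Gk$, each copy of $X_\Gb$ contributes a row of the strip, and each copy of $X_{\Gb^*}$ contributes a column. Where a row meets a column, they give the same non-contractible component, up to a shift.

Two consecutive rows meet a common column. So the difference of their degrees does not depend on $Z$, and it is the one found in (\ref{eq:Kronecker}). Homogeneity now forces the perturbation to be $0$ or $\xi_0$. If it were $0$, a single row would be a direct summand, and hence would be built from columns. This is impossible.
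\end{proof}

\subsection{Invariance}

A \emph{handlebody} will mean a handlebody bounded by $\Sigma$ capped with a disc. Equivalently, it is a cut system in $\Sigma$ up to isotopies and handleslides \cite[\S7]{OsSz1}.

\begin{thm}\label{th:handlebody}
Up to a unique homogeneous isomorphism, $T(\Gb)$ depends only on the handlebody.
\end{thm}

\begin{proof}
Fix $\alpha$, and extend $\Gb$ to a set of $2g$ disjoint feet, one for each hole. Let $f_i,f_i^*$ be the two feet of $\alpha_i$. In the proof of Lemma \ref{le:flip}, the elements $\xi_0$ of the other feet commute with $\partial_\rho$ and $\partial_{\rho'}$, and are unchanged by the slides. So $T(\Gb)$ is unchanged when $f_i$ is replaced by $f_i^*$.

Any two sets of $2g$ disjoint feet are related by braid moves. A braid move changes only one foot, so the two sets it relates contain a common $\Gb$. Hence $T=T(\Gb)$ depends only on $\alpha$.

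Consider now a handleslide that replaces $\alpha_2$ by $\alpha_2'$, where $\alpha_1,\alpha_2,\alpha_2'$ bound a pair of pants. Choose adjacent feet $x$ and $y$ of $\alpha_1$ and $\alpha_2$, whose product $xy$ is parallel to $\alpha_2'$. Let $x^*$ and $y^*$ be feet at the opposite holes. For the new cut system, $x^*$ and $xy$ are feet, while $y^*$ encloses two holes. So $y^*$ is a product of two new feet, $x'$ for $\alpha_1$ and $y'$ for $\alpha_2'$. We omit the feet of the other curves from the notation, and apply Lemmas \ref{le:transfer} and \ref{le:flip} repeatedly.

First, $T$ has type $(x,y)$ and is closed along $x$. So it has type $(x,xy)$, and then type $(x^*,xy)$.

Next, $T$ has type $(x^*,y^*)$ and is closed along $x^*$. So it has successively the types $(x',y^*)$, $(x',y')$ and $(x^*,y')$, and it is closed along $x'$ or $x^*$ at each stage.

Comparing the types $(x^*,xy)$ and $(x^*,y')$, we see that $T$ is closed along $y'$. Repeating the second argument with $f_i$ replaced by $f_i^*$, we see that it is closed along $f_i$ for $i\ge3$. We conclude by Lemma \ref{le:unique}.
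\end{proof}

\subsection{Dual arcs}

\begin{lemma}\label{le:dual}
Consider an arc system made of feet $f_1,\ldots,f_g$ and arcs $b_1,\ldots,b_g$, where exactly one end lies between the ends of $f_i$, and this end belongs to $b_i$. Let $M$ be a factorization over $R_m$. Then $\Hom(\PP_m\otimes M,T)=0$, unless $m$ is $N$ on every $b_i$. In that case, this space is $\Hom(M,K)$.
\end{lemma}

\begin{proof}
Let $I,D_1,D_2,Q$ be the four consecutive arrows at $f_i$, so that $\xi=D_1D_2$. Multiplication by $\xi_0$ appends $\xi$ to a strand $x$ that ends at $f_i$, with the coefficient $\Res(x,Q)/\Res(x,D_1)$.

Apply Lemma \ref{le:Mackey}(2) at $f_i$ to the arrows $D_2,Q$. This gives $D_2=H+P^\circ$, $Q=H+Q^\circ$ and the factor $\br{P^\circ Q^\circ}$. No strand ends at $b_i$, so $D_2=D_1+B$, where $B$ starts at $b_i$. Apply part (1) to $D_1+B=P^\circ+H$. Let $V$ be the part from $D_1$ to $P^\circ$, and $B_H$ the part from $B$ to $H$. We get the factor $\br{VB_H}$.

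The differential moves $x$ from $T^\circ$ to $V$, with the coefficient $\Res(x,Q^\circ+B_H)/\Res(x,V)$. The numerator is absorbed by the two factors, and we obtain the complex of Lemma \ref{le:Koszul}. So a subquotient is contractible unless, for every $i$, all $N$ strands ending at $f_i$ come from $b_i$ along $D_2$. This accounts for all the strands, and the remaining subquotient is $R_m$.
\end{proof}

\subsection{The category of handlebodies}

Let $\CH(\Sigma)$ be the category whose objects are the handlebodies, with $\Hom(U,V)=\Hom(T_U,T_V)$. By Theorems \ref{th:relations} and \ref{th:handlebody}, it does not depend on any choice. Its $\Hom$-spaces are finite-dimensional, as they are filtered by spaces $\Hom(M,K)$.

They are graded by double cosets. For a splitting of an integral homology sphere there is one double coset, and we obtain a relative $\BZ$-grading. The spaces $\Lambda^{\otimes k}$ that occur below are also relatively graded. Let $\tr:\Lambda\to\BF$ be the coefficient of $\xi_0\cdots\xi_{N-1}$.

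\begin{prop}\label{pr:package}
\begin{enumerate}
\item Diffeomorphisms that respect the boundary parametrization induce isomorphisms between the categories $\CH(\Sigma)$. They preserve relative gradings and depend only on the isotopy class.
\item There are fully faithful functors $\CH(\Sigma)\otimes\CH(\Sigma')\to\CH(\Sigma\natural\Sigma')$, natural and associative.
\item Let $\alpha,\beta$ be curves on a torus that meet once. Then $\End(\alpha)=\Lambda$. The spaces $\Hom(\alpha,\beta)$ and $\Hom(\beta,\alpha)$ are one-dimensional, and their generators satisfy $\tr(\theta'\circ\theta)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
The first statement holds by construction.

Juxtapose arc systems of $\Sigma$ and $\Sigma'$. Between weights with the prescribed number of strands on each surface, no strand uses the connecting arrow, and the algebra is the tensor product of the two algebras. The complexes $M_m$ and the form $w$ respect this decomposition. By Lemma \ref{le:formal}, so do the slide functors. This gives (2).

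For (3), use the system with ends $a,b,a,b$, where $a$ and $b$ are feet of $\alpha$ and $\beta$. The dimensions follow from Lemma \ref{le:dual}. Let $\theta'$ move all the strands along $\rho_2$. Let $\theta$ be the sum of all tuples made of paths $\rho_1$ and $\rho_3$. We take all coefficients to be $1$.

The element $\theta'$ is closed, since its products with the two elements $\xi_0$ vanish. The two terms in the differential of $\theta$ both give the tuples with one strand $\rho_1\rho_2\rho_3$. They have coefficient $1$, because $\chi(\rho_1+\rho_2,\rho_i)=\chi(\rho_i,\rho_2+\rho_3)=0$ for $i=1,3$. So $\theta$ is closed. The composite moves all the strands along $\rho_1\rho_2$ with coefficient $1$. It is $\xi_0\cdots\xi_{N-1}$.
\end{proof}

\section{Cobordisms}\label{se:cobordisms}

This section uses only Proposition \ref{pr:package} and the degrees of the generators of $\Lambda$.

\subsection{Tubes}

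Let $\Sigma_1$ be a torus with one boundary circle, and with curves $\alpha_1,\beta_1$ that meet once. We have a functor $G:\CH(\Sigma)\to\CH(\Sigma\natural\Sigma_1)$, given by $U\mapsto U\natural\alpha_1$ and $x\mapsto x\otimes1$. We also have the maps
$$G^!=\id\otimes\tr:\Hom(GU,GV)\to\Hom(U,V).$$

Let $\CK$ be the group of mapping classes of $\Sigma\natural\Sigma_1$ that preserve $\alpha_1$ and induce the identity on the surface $\Sigma$ obtained by compressing $\alpha_1$. It fixes every object $GU$.

\begin{lemma}\label{le:drag}
The group $\CK$ fixes the elements $G(x)$ and preserves $G^!$.
\end{lemma}

\begin{proof}
The group $\CK$ is a quotient of the framed braid group of two points on $\Sigma$. It is generated by elements supported in $\Sigma_1$, and by the elements $v_\gamma$ that drag one end of the tube along a loop $\gamma$ of $\Sigma$. The former act by graded automorphisms of $\Lambda$, so they preserve $1$ and $\tr$.

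Add a second torus $\Sigma_2$, and consider first $\Sigma_1\natural\Sigma_2$. The part of degree $p+2j$ of $\End(\alpha_1,\alpha_2)=\Lambda\otimes\Lambda$ is spanned by $\xi_j\otimes1$ and $1\otimes\xi_j$. Indeed, this degree is odd and less than $3p$. The first element is the only non-zero one that annihilates $\Hom((\alpha_1,\alpha_2),(\beta_1,\alpha_2))=\BF\otimes\Lambda$. We deduce two facts.
\begin{itemize}
\item A braiding $s$ that exchanges the two tori acts on $\Lambda\otimes\Lambda$ by exchanging the factors.
\item Let $u$ drag an end of the second tube along a loop $t$ parallel to $\beta_1$. It preserves both handlebodies above, so it fixes $\Lambda\otimes1$. It sends $1\otimes\xi_j$ to itself plus a multiple of $\xi_j\otimes1$, so it preserves $\id\otimes\tr$.
\end{itemize}

Now work on $\Sigma\natural\Sigma_1\natural\Sigma_2$. Consider the loops of $\Sigma\natural\Sigma_1$ such that dragging an end of the second tube along the loop fixes all elements $y\otimes1$ and preserves $\id\otimes\tr$, for $y\in\Hom(GU,GV)$. These loops form a subgroup. It contains $t$. It is stable under $\CK$, by naturality of the K\"unneth functor. Since $v_\gamma(t)=\gamma t$ for suitable orientations, it contains $\gamma$.

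So dragging an end of the second tube along $\gamma$ fixes $x\otimes1\otimes1$ and preserves $\id\otimes\tr\otimes\tr$. After conjugation by a suitable braiding $s$, the same holds for $v_\gamma\otimes\id$. The lemma follows.
\end{proof}

Let $\alpha$ be a non-separating curve on a surface $\Sigma'$, and let $\Sigma$ be the compressed surface. There is an identification $\Sigma'\simeq\Sigma\natural\Sigma_1$ that sends $\alpha$ to $\alpha_1$ and induces the identity on $\Sigma$. It is unique up to $\CK$. So we have well-defined maps $G_\alpha$ and $G^!_\alpha$, natural under diffeomorphisms.

Two handlebodies $V,V'$ form a \emph{surgery pair} if $V=V_0\natural\alpha_1$ and $V'=V_0\natural\beta_1$ for some decomposition of the surface. Then $\Hom(V,V')\simeq\Lambda^{\otimes(g-1)}$ has a unique non-zero element of lowest degree, which we denote by $\Theta$. It is $1\otimes\theta$ in every such decomposition.

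\begin{lemma}\label{le:commute}
Consider the operations $G$, $G^!$ and composition with $\Theta$. Two of them commute whenever they take place in distinct torus summands.
\end{lemma}

\begin{proof}
Write the surface as $\Sigma\natural\Sigma_1\natural\Sigma_2$. An operation on $\Sigma_1$ is computed by first applying a braiding $s$. We have seen that $s$ exchanges the factors of $\Lambda\otimes\Lambda$. The elements $\Theta$ are recognized by their degree, so $G(\Theta)=\Theta$, and both composites of two elements $\Theta$ are $1\otimes\theta\otimes\theta$. Since $G$ is a functor and $G^!$ is linear over its image, the lemma follows.
\end{proof}

\subsection{Naturality}\label{se:naturality}

Given a pointed $3$-manifold $Y$, consider Heegaard surfaces $\Sigma$ that meet the ball in its equator, with handlebodies $U$ and $V$. We put $H_p(Y)=\Hom(U,V)$.

By \cite[Theorem 2.38]{JTZ}, this defines a functor on diffeomorphisms, trivial on isotopies, once we give isomorphisms for handleslides, diffeomorphisms and stabilizations that satisfy four axioms. The axioms are functoriality, commutativity of the distinguished rectangles, continuity, and invariance under the simple handleswap.

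The results of \cite{JTZ} and \cite{Ju} are stated for sutured manifolds, whose isotopies may rotate the suture. Our categories depend on a parametrization of $\partial\Sigma$. To reconcile the two, remove the ball and two vertical strands near it, so that $R_+$ and $R_-$ are pairs of pants. Given a Heegaard diagram of any such sutured manifold, order its three boundary circles and cap the last two. Consider the pairs made of a point of the first circle and an isotopy class of arcs in $R_-$ from this point to the second circle. They form a contractible space, which we use to choose the base point. So $\Hom(U,V)$ is well defined. The sum over the orderings is an invariant of abstract diagrams, to which the cited theorems apply, and we keep one summand. The two extra circles play no role below.

Handleslides act by the identity. A stabilization acts by $x\mapsto\Theta\circ G_\alpha(x)$, where $\alpha$ is the new curve of $U$. In a suitable decomposition this map is $x\mapsto x\otimes\theta$, so it is an isomorphism.

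Functoriality and continuity follow from Proposition \ref{pr:package}(1). The rectangles commute by the naturality of $G$ and $\Theta$, and by Lemma \ref{le:commute}. A simple handleswap is supported in a genus two summand that represents $S^3$. It acts by an automorphism of the corresponding tensor factor, which is $\BF$. So it acts by the identity. This proves naturality, and Proposition \ref{pr:package} gives Theorem \ref{th:main}(1).

\subsection{Surgery maps}

By \cite[Theorem 1.7]{Ju}, a functor on cobordisms is defined by maps for surgeries on framed spheres of dimensions $0$, $1$ and $2$. These must be natural under diffeomorphisms, commute for disjoint spheres, give the standard diffeomorphism on a cancelling pair, and be unchanged when the orientation and the framing of the sphere are both reversed. We define them as follows.
\begin{itemize}
\item For a $0$-sphere, choose $\Sigma$ meeting the two balls in equatorial discs. The surgery adds a tube to $\Sigma$, with belt circle $\alpha$. We use $G_\alpha$.
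\item For a framed knot, choose $\Sigma$ so that the knot is the core of a handle of $V$. The surgery replaces $V$ by $V'$, where $(V,V')$ is a surgery pair. We compose with $\Theta$.
\item For a non-separating $2$-sphere, choose $\Sigma$ meeting it in its equator $\alpha$. We use $G_\alpha^!$.
\end{itemize}

In each case, the allowed surfaces are the Heegaard surfaces of the complement of the sphere, with equatorial sutures, or with the boundary torus on the side of $V$. Any two are related by isotopies and stabilizations away from the sphere. The maps commute with these by Lemma \ref{le:commute}, so they are well defined. They are natural, and unchanged by the reversal. For two disjoint spheres, choose $\Sigma$ adapted to both and apply Lemma \ref{le:commute} again.

A cancelling pair of handles of indices $1$ and $2$ lies in a ball. Choose $\Sigma$ meeting that ball in a standard disc. The composite is $\Theta\circ G_\alpha$, which is the stabilization map. This is the map induced by the standard diffeomorphism.

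For a cancelling pair of indices $2$ and $3$, the knot is a $0$-framed unknot in a ball. Stabilize $\Sigma$ in that ball. The composite is
$$x\otimes\theta\mapsto x\otimes(\theta'\circ\theta)\mapsto x,$$
by Proposition \ref{pr:package}(3). This is the destabilization map, as required. The construction of the functor $H_p$ is complete.

\section{Stein domains}\label{se:Stein}

This section is devoted to the proof of Theorem \ref{th:exotic}.

\subsection{Vanishing}

A summand $S^2\times S^2$ is given by two $2$-handles along a $0$-framed Hopf link in a ball. On a stabilized surface, the map is $x\otimes\theta\mapsto x\otimes(\theta\circ\theta'\circ\theta)$. The element $\theta'\circ\theta$ has positive degree, so it acts by zero on the one-dimensional space $\Hom(\alpha,\beta)$. Hence the map vanishes.

\subsection{Non-vanishing}

We start in genus one. Use the system with ends $b,b',b,b'$, and let $\alpha$ be the core of the annulus of Lemma \ref{le:flip}. By (\ref{eq:Kronecker}), $T_\alpha$ contains $X_{b'}$, and the quotient is built from objects with a strand on $b$. Let $\beta$ be the curve with foot $b$. By Lemma \ref{le:dual}, the restriction map
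$$\Hom(T_\alpha,T_\beta)\to\Hom(X_{b'},T_\beta)=\BF$$
is an isomorphism. The curves $\alpha$ and $\beta$ differ by a Dehn twist along $b'$. We have shown that, for one sign of the twist,
\begin{equation}\label{eq:genusone}
\theta\ \text{ induces an isomorphism }\ \Hom(X_{b'},T_\alpha)\to\Hom(X_{b'},T_\beta).
\end{equation}

A Stein domain $X$ is a Lefschetz fibration over the disc, whose fibre $S$ has connected boundary and whose vanishing cycles are non-separating \cite{LoPi,AkOz}. Let $\Sigma=S\natural(-S)$ and $V_0=S\times[0,1]$. Fix a sign $\epsilon$, and write $\mathrm{tw}_c$ for the Dehn twist along $c$. There are non-separating curves $c_1,\ldots,c_k$ on $S$ with the following property. Put $V_j=\mathrm{tw}_{c_1}^\epsilon\cdots\mathrm{tw}_{c_j}^\epsilon V_0$. Then each $(V_{j-1},V_j)$ is a surgery pair, and
$$\Theta\circ\cdots\circ\Theta\in\Hom(V_0,V_k)$$
is one of $H_p(X)$ and $H_p(-X)$. We show that it is non-zero for a suitable $\epsilon$.

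Let $\Gq=\{q_1,\ldots,q_g\}$ be an arc system of $-S$, and put $Z=X_\Gq$. By Lemma \ref{le:transfer}, $Z$ does not depend on $\Gq$, and it is fixed by mapping classes supported in $S$. The doubles of the proper arcs dual to the $q_i$ form a cut system of $V_0$. By Lemma \ref{le:dual}, $\Hom(Z,T_{V_0})$ is one-dimensional, and hence so is every $\Hom(Z,T_{V_j})$. It is enough to show that $\Theta$ induces an isomorphism between consecutive spaces. After applying a mapping class of $S$, we can assume $j=1$.

The curve $c_1$ and its mirror image in $-S$ bound an annulus in $V_0$. So $V_1$ is also obtained from $V_0$ by the opposite twist along the mirror image. Choose $\Gq$ in standard form, with ends $q_1,q_2,q_1,q_2,\ldots$ and with $q_1$ parallel to that image. Choose feet as in Lemma \ref{le:dual}, so that the list of ends begins with
$$f_1,\ q_1,\ f_1,\ q_2,\ q_1,\ f_2,\ q_2,\ f_2.$$
Slide the first end of $q_2$ over $q_1$, then over $f_1$, then over $q_1$. These are inverse slides, and they lead to a list that begins with $f_1,q_1,f_1,q_1$. Let $Z'$ be the object with $N$ strands on each of the resulting arcs $q_i$.

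The first and third moves do not change the object, by Lemma \ref{le:transfer}. For the second, the inclusion of the leading term gives a map $Z'\to Z$. Its cone is built from objects with a strand on $f_1$, so it has no maps to $T_{V_0}$, by Lemma \ref{le:dual}. Hence the composite $Z'\to Z\to T_{V_0}$ is non-zero.

Now $Z'$, $T_{V_0}$, $T_{V_1}$ and $\Theta$ all decompose as tensor products along the first torus. Choose $\epsilon$ so that (\ref{eq:genusone}) applies. Then the composite $Z'\to T_{V_0}\to T_{V_1}$ is non-zero, hence so is $Z\to T_{V_0}\to T_{V_1}$. This proves the first statement of Theorem \ref{th:exotic}.

\subsection{An exotic pair}

Let $M$ be the Milnor fibre of $x^2+y^3+z^7$, and let $B$ be the trace of $(-1)$-surgery on the right-handed trefoil. Both are simply connected Stein domains, with boundary the Brieskorn sphere $\Sigma(2,3,7)$. Put
$$X=M\natural B\qquad\text{and}\qquad X'=(B\natural B)\,\#\,(S^2\times S^2)\,\#\,\mathbf{CP}^2\,\#\,8\overline{\mathbf{CP}}{}^2.$$
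These have the same boundary, which is a homology sphere. Both have odd intersection forms with $b^+=2$ and $b^-=11$. So they are homeomorphic \cite{Fr,Bo}. The vectors $H_p(\pm X')$ vanish, while one of $H_p(\pm X)$ does not. \qed

\section{Euler characteristic}\label{se:Euler}

\subsection{Configuration spaces}

Let $\mathbf H$ be the Borel--Moore homology in degree $n$ of the space of $n$ unordered points on $\Sigma$, relative to the configurations with a point on the boundary interval, with coefficients in the group ring of the Heisenberg group \cite{BPS,DeMa}. Let $\sigma$ be the class of a counterclockwise half twist, and put $t=-\sigma$. A weight $m$ determines a cell, made of the configurations with $m_a$ points on each arc $a$. Oriented lifts of these cells form a basis of $\mathbf H$.

Specialize $t$ to $\zeta^{-2}$, and tensor with the Schr\"odinger representation of the Heisenberg group. Call a cell \emph{small} if all its weights are at most $N$. We use the following results.
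\begin{itemize}
\item The small cells, for all $n$, span a projective representation of the mapping class group. It is isomorphic to Lyubashenko's representation $\varrho$ on $\mathfrak u^{\otimes g}$, where $\mathfrak u$ is the small quantum group of $\mathfrak{sl}_2$. In each handle, the cell with weights $(a,b)$ corresponds to the span of the elements $E^{N-b}1_cF^{(a)}$, where the $1_c$ are the Cartan idempotents \cite[Theorem 6.1]{DeMa}.
\item The unit $1\in\mathfrak u^{\otimes g}$ and the counit $\varepsilon$ are the invariants of the two handlebodies $U_0$ and $V$ of the standard splitting of $S^3$. Up to a root of unity, the Hennings invariant of the splitting $(\phi U_0,V)$ is $\varepsilon(\varrho(\phi)1)$, where Dehn twists act by conjugates of the ribbon element \cite{KeLy}.
\item For integral homology spheres, the Hennings invariant equals $\tau_\zeta$ \cite[Theorem 1.1]{CKS}.
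\end{itemize}
In particular, $1$ and $\varepsilon$ are supported on a single cell $X$. It has $N$ points on each of $g$ arcs, which are feet of $U_0$ and are dual to feet of $V$.

\subsection{Grothendieck groups}

Let $K_0$ be the Grothendieck group of $\Tw(\CA)$, with $t$ acting by the shift of polynomial degree. It is a module over the group of loops in $\CG$.

\begin{prop}\label{pr:K0}
There is an equivariant map $K_0\to\mathbf H$ that sends graded projectives to oriented lifts of the corresponding cells. It commutes with slides, up to an overall change of lift and orientation.
\end{prop}

\begin{proof}
We define a \emph{transport} $\tau_i$ along $\rho_i$ on both sides. On graded projectives, it is the shift by $(\rho_i,0,0)$. On cells, consider the face where a point reaches the end $i$, and move that point along the boundary to the end $i+1$. We obtain a face of another cell, and we lift and orient that cell so that the faces match.

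On both sides, two transports commute unless the arrows are consecutive. For consecutive arrows, $\tau_i$ followed by $\tau_{i+1}$ is $t$ times the composite in the other order. For projectives, this is the definition of $\chi$. For cells, a point passes beneath the end of an arc in one case, and in the other it takes the place of the nearest point on that arc. The two motions differ by a half twist, and the orientations by a transposition.

The transports and their squares form the $2$-skeleton of the $n$-th symmetric product of the quiver. Since $n\ge2$, its fundamental group is the group of closed flows. So every loop with zero flow is a product of squares, and there is a map that commutes with transports.

Consider a slide along $\rho$, and put $l=m_a$. We have
\begin{equation}\label{eq:K0}
[M_m]=\sum_j(-1)^j\binom{l+j}{j}_t\,\tau_\rho^{-j}[\PP],
\end{equation}
where $\PP$ is the leading term. The same formula holds for cells. Indeed, push $c$ onto the boundary at $\rho$, which cuts it into copies of $a$ and $b$. Then merge the $j$ points on the copy of $a$ with the $l$ points on $a$. Each exchange of two points contributes $t$.

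It remains to compare the transports of $\Ga'$. On the algebraic side, they are read from the basis $\br{-w}\pi$, with the fixed strands of $c$ placed at $c_b$. Along an arrow other than $F$ and $P$, we have $\br{w}=1$. The new transport is then the old transport of leading terms, taken along $\rho$ and then $O$ in the case of $O$. Along $F$ and $P$, the factor $\br{w}$ is a resultant of degree $\pm l$. The new transport then matches a leading term with the summand of (\ref{eq:K0}) that has $j=1$ and coefficient $-t^l$. The same rules hold for cells, since that summand is the one in which the moving point lies at the far end of $a$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}(2)}

An integral homology sphere $Y$ has a splitting $(U,V)$ with $U=\phi U_0$, where $\phi$ is in the Torelli group \cite{Mo}. Let $z$ be the primitive $2p$-th root of unity with $z^{-2}=t=\zeta^{-2}$.

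\subsubsection{The two handlebodies}

Let $X_U\in K_0$ be the class of the projective with $N$ strands on each foot of $U$. By (\ref{eq:Kronecker}), a lift of $T_U$ has class $\sum_{\gamma\in L_U}X_U\gamma$, tensored with $K$. Here $L_U$ is the group generated by the $g$ loops $\tau_\rho^{-1}\tau_{\rho'}$, one for each handle. It lifts the kernel of $H_1(\Sigma)\to H_1(U)$.

On the quantum side, $\varrho(\phi)1$ is proportional to a vector $X_U\otimes v$. This vector is projectively invariant under the half twist of a handle of $U$, which exchanges the feet $f$ and $f^*$. Expand both descriptions by (\ref{eq:K0}) in the system $\Gk$, and compare the terms with $j=0$ and $j=1$. We find that $v$ is fixed by $L_U$.

Taking the Euler characteristic of maps to a lift of $T_V$ gives a functional $\ell$ on $K_0$. More precisely, on a factorization built from $K$ and a complex, we divide the graded rank of each component by that of $K$. By Lemma \ref{le:dual}, $\ell$ is supported on the lifts of $X$ in one coset of the kernel of $H_1(\Sigma)\to H_1(V)$. We can assume $\ell(X)=1$.

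Both $\ell$ and $\varepsilon$ vanish on small cells with a point on a foot of $V$, for both feet of each handle. Take the cell with one point on a foot and $N-1$ points on the dual arc, and expand it by (\ref{eq:K0}) for each of the two feet. Since $1+t+\cdots+t^{N-1}\ne0$, we find that $\ell$ and $\varepsilon$ are invariant under the same lift $L_V$ of that kernel.

Since $Y$ is a homology sphere, every loop can be written uniquely as $\pm t^k\gamma'\gamma$, with $\gamma'\in L_V$ and $\gamma\in L_U$. In the system adapted to $V$, write the part of $X_U$ supported on the cell $X$ as $\sum_ic_iX\gamma_i'\gamma_i$, with $c_i\in\BZ[t^{\pm1}]$. Then the Euler characteristic of $H_p(Y)$ is
$$e(Y)=\sum_{\gamma\in L_U}\ell(X_U\gamma)=\sum_ic_i,$$
and we have
$$\varepsilon(X_U\otimes v)=e(Y)\,\varepsilon(X\otimes v).$$

\subsubsection{Normalization}

Write $1=X\otimes v_0$. The Torelli element $\phi$ acts on the finite Heisenberg group by an inner automorphism. So the homological action of $\phi$ can be normalized to act on the Schr\"odinger representation by an element of that group. We can therefore take $v=hv_0$, with $h$ in the Heisenberg group. Decomposing $h$ along $L_V$ and $L_{U_0}$, we see that $\varepsilon(X\otimes v)$ is a root of unity.

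With this normalization, the action of $\phi$ on small cells has determinant a root of unity. Indeed, the formulas (\ref{eq:K0}) preserve small cells and are triangular, with monomials on the diagonal. The determinant of $\varrho(\phi)$ is also a root of unity, as are the eigenvalues of the ribbon element. So the scalar that relates the two actions is a root of unity.

We deduce that $e(Y)$ is $\tau_\zeta(Y)$ times a root of unity. Both lie in $\mathbf Q(\zeta)$, so this root of unity can be taken to be $\pm\zeta^j$. The opposite orientation convention replaces $\zeta$ by $\zeta^{-1}$. This completes the proof of Theorem \ref{th:main}. \qed

\end{document}
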